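# The Kato–Kuzumaki conjecture for finitely generated fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finitely generated field of transcendence degree $n$ over $\mathbf F_p$ has the property $C_i^q$ if and only if $i+q\ge n+1$. This is the full Kato–Kuzumaki conjecture for these fields, including its $p$-primary part. The case $q=1$ is the main theorem of Gambardella and Shaw. We also obtain partial results for function fields over local fields and over totally imaginary number fields.

## 1. Introduction

Write $\mathrm K_q$ for Milnor K-theory. Let $X$ be a scheme locally of finite type over a field $K$, and let $L/K$ be an extension. The *norm group* $N_q(X/L)\subset \mathrm K_q(L)$ is generated by the norms from the finite extensions $L'/L$ with $X(L')\neq\emptyset$. The field $K$ is $C_i^q$ if $N_q(Z/L)=\mathrm K_q(L)$ for every finite extension $L/K$ and every hypersurface $Z\subset\mathbf P^m_L$ of degree $d$ with $d^i\le m$.

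Kato and Kuzumaki [KK] conjectured that a field is $C_i^q$ exactly when its cohomological dimension, suitably modified at the characteristic, is at most $i+q$. Merkurjev and Colliot-Thélène–Madore constructed counterexamples, but the conjecture remains open for most fields of arithmetic interest.

### Previous results

A finitely generated field of transcendence degree $n$ over $\mathbf F_p$ has dimension $n+1$. On the critical line $i+q=n+1$, three cases were known.

* The case $q=0$ follows from theorems of Chevalley, Lang and Nagata.
* The case $q=n+1$ follows from the norm residue theorem [KK].
* The case $q=1$ is the main theorem of Gambardella and Shaw [GSh]. It builds on work of Wittenberg [Wi], Izquierdo [Iz] and Kartas [Ka].

To my knowledge no case with $2\le q\le n$ was known. As noted in [GSh, §6.1], the property $C_1^2$ was open even for the perfection of $\mathbf F_p(x,y)$.

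For other fields, Izquierdo [Iz] proved the conjecture for $\mathbf C(x_1,\dots,x_n)$. Gambardella and Kartas [GK] recently proved it for iterated Laurent series over that field, and for the perfections of iterated Laurent series fields over $\mathbf F_p$ or over $\overline{\mathbf F}_p(x_1,\dots,x_n)$. These results do not cover function fields over a finite field.

### New results

A field is *PAC* if every geometrically integral variety over it has a rational point.

**Theorem A.** *Let $K$ be a finitely generated field of transcendence degree $n$ over $\mathbf F_p$. Then $K$ is $C_i^q$ if and only if $i+q\ge n+1$. The "if" part also holds when $\mathbf F_p$ is replaced by any perfect PAC field.*

**Theorem B.** *Let $k$ be a non-archimedean local field or a totally imaginary number field. Let $K/k$ be finitely generated of transcendence degree $n$, let $0\le q\le n$, and let $Z\subset \mathbf P^m_K$ be a hypersurface of degree $d$ with $d^{\,n+1-q}\le m$. Then*
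$$\{a,\beta\}\in N_{q+1}(Z/K)\qquad\text{for all } a\in k^\times,\ \beta\in \mathrm K_q(K).$$
*If $K=k(x)$ and $d\le m$, then $N_2(Z/K)=\mathrm K_2(K)$.*

Theorem B has the conjectured bound on $d$, but for general $K$ it treats only symbols with a constant entry. Its case $q=0$ is essentially in [GSh]. For $p$-adic $k$, its last assertion is due to Izquierdo and Lucchini Arteche [ILA].

### Method

As in [Iz] and [GSh], we pass to the subfield generated by the entries of a symbol. The problem is then to show that $\{x_1,\dots,x_q\}\in \mathrm K_q(\mathbf F_p(x_1,\dots,x_q))$ is a sum of suitable norms.

To argue by induction on $q$, we replace hypersurfaces by arbitrary schemes that have points in certain valued fields, called *test fields*, and in function fields of curves over algebraically closed fields. The main new step is Proposition 3.1: over $F(x)$, with $F$ a test field, $x$ lies in the norm group of every such scheme. Its proof follows the segment from $0$ to $\infty$ in the valuation-theoretic projective line, using semistable models of curves.

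The use of tame valued fields in this subject comes from [Ka] and [GK]. The auxiliary "independent" point in Lemma 3.6 is inspired by the proof of the local–global principle in [Iz].

## 2. Test fields

Valuations have arbitrary rank and may be trivial. For a valued field $L$ we write $O_L$, $\tilde L$ and $L^h$ for its valuation ring, residue field and henselization. A finite extension of a henselian field is *unramified* if its residue extension is separable of the same degree. The *Gauss valuation* on $L(t_1,\dots,t_r)$ is the unique extension for which the $t_j$ are units with algebraically independent residues over $\tilde L$.

We use the following facts from [FJ, Ch. 11].

* Infinite algebraic extensions of finite fields are PAC, and so are algebraic extensions of PAC fields.
* A PAC field is infinite, has projective absolute Galois group, and is existentially closed in every regular extension.

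**Definition.** A *test field* is a henselian valued field $F$ whose residue field is PAC and all of whose finite extensions are unramified.

A test field $F$ and its residue field are perfect, and the value group is divisible. Test fields are tame in the sense of [Ku]. Algebraic extensions of test fields are test fields. A perfect PAC field with the trivial valuation is a test field.

If $H$ is a henselian valued extension of a test field $F$, then $F$ is algebraically closed in $H$ if and only if $\tilde F$ is algebraically closed in $\tilde H$.

**Lemma 2.1.** *Let $H$ be a henselian valued field.*

(a) *If $\tilde H$ is perfect and PAC, some algebraic extension of $H$ is a test field with residue field $\tilde H$.*

(b) *In general, $H$ has a valued extension $E$ that is a test field and satisfies:*

$(\ast)$ *$H$ is separably closed in $E$, and $E/H$ has a transcendence basis of units whose residues are algebraically independent over $\tilde H$.*

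*Proof.* (a) The surjection $\operatorname{Aut}(\bar H/H)\to G_{\tilde H}$ splits by projectivity. Take the fixed field in $\bar H$ of the image of a section.

(b) We give three henselian extensions $H_1/H$ satisfying $(\ast)$. We use that $H'\otimes_H H(\mathbf t)^h=H'(\mathbf t)^h$ for finite separable $H'/H$, which follows from the uniqueness of the Gauss valuation.

1. Take the perfect closure of $H$.
2. Let $H'/H$ be finite Galois with group $G$. Let $G$ act on $H'(t_g:g\in G)^h$, acting on $H'$ and permuting the variables regularly. Let $H_1$ be the fixed field. The action on the residue field is faithful, so $H'H_1/H_1$ is unramified. An element of $H_1$ that is separable algebraic over $H$ lies in $(H')^G=H$.
3. Let $V$ be a geometrically integral $\tilde H$-variety. Write $\tilde H(V)$ as a finite separable extension of $\tilde H(\mathbf t)$, and let $H_1$ be the corresponding unramified extension of $H(\mathbf t)^h$. Then $V(\tilde H_1)\ne\emptyset$. Since $V$ is geometrically integral, $H'\otimes_HH_1$ is a field for every finite separable $H'/H$.

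Property $(\ast)$ passes to towers, including transfinite ones. Applying these steps successively gives a perfect extension $H^+$ satisfying $(\ast)$, over which every finite Galois extension of $H$ becomes unramified, and in whose residue field every geometrically integral $\tilde H$-variety has a point. Take $E=H^+\cup H^{++}\cup\cdots$. ∎

The next lemma also follows from the transfer theorem for the strong $C_1^0$ property in [GK]. We include a proof along the same lines, using the dévissage of [ELW] and [Wi].

**Lemma 2.2.** *Let $M$ be a finitely generated extension of transcendence degree $j$ of a test field $F$. Every hypersurface of degree $d$ in $\mathbf P^m_M$ with $d^{j+1}\le m$ has a zero-cycle of degree one.*

*Proof.* We may assume that $F$ is algebraically closed in $M$. For a prime $\ell$, let $F_\ell$ be the fixed field of an $\ell$-Sylow subgroup of $G_F$. It suffices to show that each $F_\ell$ is $C_1$. Indeed, $MF_\ell$ is then $C_{j+1}$ by the Lang–Nagata theorem [Na], which gives a point of degree prime to $\ell$.

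A hypersurface of degree $d\le m$ in $\mathbf P^m$ has $\chi(\mathcal O)=1$. So it suffices to prove the following claim.

*If $F$ is a test field with $G_F$ pro-$\ell$, then every projective $F$-scheme $Z$ with $\ell\nmid\chi(\mathcal O_Z)$ has an $F$-point.*

By dévissage there is an integral closed $V\subset Z$ with $\ell\nmid\chi(\mathcal O_V)$. Choose one of minimal dimension. Coherent sheaves on $V$ with smaller support then have Euler characteristic divisible by $\ell$. Hence
$$\chi(\mathcal O_{V'})\equiv\chi(\mathcal O_V)\pmod \ell$$
for every projective birational morphism $V'\to V$ with $V'$ integral. Taking the normalization shows that $F$ is algebraically closed in $L=F(V)$. This proves the claim when the valuation is trivial. In particular, the claim holds over $\tilde F$.

Suppose now that the valuation is nontrivial. We show that it has an extension to $L$ whose residue field is regular over $\tilde F$. If not, every extension $w$ satisfies $w(f(g))>0$ for some $g\in L$ and some monic $f\in O_F[T]$ whose reduction has no root in $\tilde F$. The space of extensions is compact in the constructible topology, so finitely many pairs $(f_1,g_1),\dots,(f_r,g_r)$ suffice.

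Embed $V$ in $\mathbf P^m_F$ and use the $g_i$ to map $\operatorname{Spec}L$ to $\mathbf P^m_{O_F}\times(\mathbf P^1_{O_F})^r$. The closure of the image is flat and projective over the valuation ring $O_F$, hence finitely presented. Its special fibre therefore has Euler characteristic prime to $\ell$, and so has an $\tilde F$-point. A valuation of $L$ centred at this point satisfies none of the inequalities $w(f_i(g_i))>0$. This is a contradiction.

For the valuation just found, $\tilde F$ is existentially closed in $\tilde L$. The value group of $F$ is nontrivial and divisible, so it is existentially closed in that of $L$. By Kuhlmann's theorem [Ku, Thm. 1.4], a tame field is existentially closed in every valued extension with these two properties. Hence $V(F)\neq\emptyset$. ∎

## 3. The rational function field over a test field

**Proposition 3.1.** *Let $F$ be a test field, let $K=F(x)$, and let $X$ be a $K$-scheme locally of finite type. Suppose that $X(\bar F(x))\neq\emptyset$ and that $X(E)\ne\emptyset$ for every test field $E$ containing $K$. Then $x\in N_1(X/K)$.*

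The proof occupies this section. Write $v,O,\mathfrak m,\kappa,\Gamma$ for the valuation, valuation ring, maximal ideal, residue field and value group of $F$.

The local ring of a smooth $O$-scheme at a generic point of its special fibre is essentially étale over a Gauss valuation ring. It is therefore a valuation ring with value group $\Gamma$. We use this several times.

### 3.1. Set-up

Fix a finite Galois extension $F'/F$, of degree $e$, with $X(F'(x))\ne\emptyset$. Put
$$Q=\operatorname{Div}(\mathbf P^1_F)\big/\operatorname{div}N_1(X/K).$$
Classes of degree zero in $Q$ are killed by $e$.

**Lemma 3.2.** *Let $\mathcal G$ be a smooth commutative quasi-projective $O$-group scheme with connected special fibre. Then the norm $\mathcal G(O_{F'})\to\mathcal G(O)$ is surjective.*

*Proof.* The algebra $O_{F'}$ is finite étale and Galois over $O$. The fibre of the norm $\operatorname{Res}_{O_{F'}/O}\mathcal G\to\mathcal G$ over an $O$-point becomes isomorphic to $\mathcal G^{e-1}$ over $O_{F'}$. It is thus smooth with geometrically integral special fibre. It has a $\kappa$-point because $\kappa$ is PAC, and this point lifts by Hensel's lemma. ∎

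Taking $\mathcal G=\mathbf G_m$ and using the divisibility of $\Gamma$, we get $F^\times\subset N_1(X/K)$. So it suffices to prove that **the points $0$ and $\infty$ have the same class in $Q$.**

An *$X$-curve* is a smooth projective geometrically connected $F$-curve $Y$ with a finite morphism $x:Y\to\mathbf P^1_F$ such that $X(F(Y))\neq\emptyset$. For $P\in Y(F)$, let $[P]\in Q$ be the class of $x(P)$.

### 3.2. Semistable models

Let $Y$ be an $X$-curve and let $S$ be a finite set of at least three closed points. The moduli stack of stable pointed curves is proper and Deligne–Mumford over $\mathbf Z$ [Kn]. So $(Y_{\bar F},S(\bar F))$ has a unique stable pointed model over $O_{\bar F}$. This ring is a union of finite étale Galois $O$-algebras, and the model is canonically polarized. Hence it descends to $O$.

We obtain a flat projective *model* $\mathcal Y/O$ with at most nodal special fibre. The closure $\mathcal S$ of $S$ is finite étale over $O$ and lies in the smooth locus.

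Let $z$ be a $\kappa$-point of the special fibre that is either smooth or a *split* node, meaning that both branches are rational. Let $A$ be the henselized local ring of $\mathcal Y$ at $z$.

* If $z$ is smooth, $A$ is the henselization of $O[u]$ at $(\mathfrak m,u)$. If $z\in\mathcal S$, we choose $u$ to define $\mathcal S$. Put $\lambda=+\infty$.
* If $z$ is a split node, $A$ is the henselization of $O[u,u']/(uu'-\pi)$ at $(\mathfrak m,u,u')$, with $0\ne\pi\in\mathfrak m$ [SGA7, XV.1.3.2]. Put $\lambda=v(\pi)$.

The *$u$-branch* is the branch of the special fibre at $z$ on which $u$ is a parameter. If $H$ is a henselian valued extension of $F$ and $r\in H$ satisfies $0<v(r)<\lambda$, there is a unique local $O$-homomorphism $A\to O_H$ with $u\mapsto r$.

**Lemma 3.3.** *If the divisor of $f\in F(Y)^\times$ is supported in $S$, then*
$$f=cu^s\varepsilon\qquad\text{with } c\in F^\times,\ s\in\mathbf Z,\ \varepsilon\in A^\times.$$
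*If $z$ is smooth, then $s=0$ when $z\notin\mathcal S$, and otherwise $s$ is the order of $f$ at the point of $S$ reducing to $z$.*

*Proof.* We first show that an element $a/b\in A\otimes_OF$, with $a\in A$ and $0\neq b\in O$, lies in $A$ if it is integral at the generic points of the branches. By prime avoidance, $ha\in bA$ for some $h\in A$ that is a non-zero-divisor in the reduced ring $A/\mathfrak mA$. By [EGA, IV.11.3.7], applied to étale neighbourhoods, $h$ is a non-zero-divisor in $A$ and $A/hA$ is $O$-flat. So $h$ is a non-zero-divisor in $A/bA$, and $a\in bA$.

In the smooth case, $f/u^s$ is a unit of $A\otimes_OF$ for the stated $s$. Divide it by a constant to make it a unit at the generic point of the branch. Then it and its inverse lie in $A$.

In the nodal case, $f$ and $u$ are units of $A\otimes_OF$. Choose $c$ so that $f/c$ is a unit at the generic point of the $u$-branch. Let $s$ be the order at $z$ of its reduction on that branch, and put $g=f/(cu^s)$. One of $g$ and $g^{-1}$ is integral at the generic point of the other branch, and so lies in $A$. Its restriction to the $u$-branch does not vanish at $z$, so it is a unit. ∎

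This lemma does not involve $X$. It also applies after base change to the test field $\bar F$, where every closed point of the special fibre is rational and every node is split.

**Lemma 3.4.** (a) *If $P,P'\in Y(F)$ reduce to smooth points of the special fibre lying on the same component, then $[P]=[P']$.*

(b) *If $R\in Y(F)$ reduces to a split node, and $P\in Y(F)$ reduces to a smooth point of the special fibre lying on a component through that node, then $[R]=[P]$.*

*Proof.* Let $D$ be a divisor on $Y$ such that $\mathcal O(D)$ extends to a line bundle on $\mathcal Y$ of degree zero on every geometric component of the special fibre. We claim that $x_*D=0$ in $Q$.

By Deligne's theorem [BLR, 9.4/1], $\operatorname{Pic}^0_{\mathcal Y/O}$ is a smooth quasi-projective group scheme with connected fibres. Our line bundle defines an $O$-point of it [BLR, 9.2/13]. By Lemma 3.2, and since $Y(F)\neq\emptyset$, we can write
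$$D=\operatorname{div}(g)+N_{F'/F}D',$$
where $D'$ is a divisor of degree zero on $Y_{F'}$. Choose $g'\in F'(x)^\times$ with divisor $x_*D'$. Then $x_*D$ is the divisor of
$$N_{F(Y)/K}(g)\,N_{F'(x)/K}(g')\in N_1(X/K).$$
This proves the claim. A component with a smooth rational point is geometrically irreducible, so (a) follows.

For (b), the components through the node are geometrically irreducible, because their normalizations have rational points. By the PAC property and Hensel's lemma, choose $P_1,P_2\in Y(F)$ with smooth reductions on the component of the $u$-branch and on the component of the other branch, respectively.

Let $r=u(R)$, so that $0<v(r)<\lambda$. Choose $\rho\in\mathfrak m$ with $v(r)+e\,v(\rho)=\lambda$. Let $R'\in Y(F)$ be the point reducing to the node with $u(R')=\rho$. Set
$$h=(u-r)(u-\rho)^e/u .$$
The constant term of the numerator is $\varepsilon_0\pi$ with $\varepsilon_0\in O^\times$. Hence $h\in A$ and
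$$h\equiv u^e+\varepsilon_0u'\pmod{\mathfrak mA}.$$
Eliminating $u'$ gives $A/hA\cong O[u]/\big((u-r)(u-\rho)^e\big)$, which is finite and free over $O$.

Thus $\operatorname{Spec}(A/hA)$ is a closed subscheme $\mathcal D\subset\mathcal Y$, flat over $O$, whose special fibre is a Cartier divisor. So $\mathcal D$ is a relative Cartier divisor. Its generic fibre is $R+eR'$. It has degree $e$ on the $u$-branch and degree $1$ on the other branch.

The claim therefore applies to $R+eR'-eP_1-P_2$, and gives
$$[R]-[P_2]=e([P_1]-[R'])=0.$$
By symmetry $[R]=[P_1]$. Together with (a), this proves (b). ∎

### 3.3. Vertices

For $\gamma$ in an ordered group containing $\Gamma$, define a valuation on $K$ by
$$v_\gamma\Big(\sum a_jx^j\Big)=\min_j\big(v(a_j)+j\gamma\big).$$
A *vertex over* $\gamma\in\Gamma$ is a finite extension $L/K$ with $X(L)\ne\emptyset$, together with a valuation extending $v_\gamma$ whose residue field is regular over $\kappa$. Then $L=F(Y)$ for an $X$-curve $Y$, and the value group of $L$ is $\Gamma$.

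For a finite set $\Sigma\subset O_L$, let $U(\Sigma)$ be the set of $P\in Y(F)$ at which every $g\in\Sigma$ is regular with $g(P)\in O$.

**Lemma 3.5.** *Every set $U(\Sigma)$ is nonempty, and $[P]$ is constant on some $U(\Sigma)$.*

*Proof.* Put $y=x/b$, where $b\in F$ and $v(b)=\gamma$. The residue $\bar y$ is transcendental over $\kappa$. Take a model for which $S$ contains the zeros and poles of $y$ and $y-1$.

Suppose that the valuation of $L$ is centred at a closed point. Lemma 3.3 over $\bar F$ shows that some product $y^a(y-1)^{a'}$, with $(a,a')\neq(0,0)$, is a constant times a unit at that point. Its residue is then algebraic over $\kappa$, which is false. So $O_L$ is the local ring at the generic point of a component $C$, and $C$ is geometrically integral.

The elements of any $\Sigma$ are regular on a neighbourhood of this generic point. That neighbourhood contains a smooth $\kappa$-point of the special fibre, which lifts to a point of $U(\Sigma)$.

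For the second assertion, choose a smooth affine neighbourhood whose special fibre lies in $C$, and let $\Sigma$ generate its ring over $O$. All points of $U(\Sigma)$ reduce into this neighbourhood, so Lemma 3.4(a) applies. ∎

Denote this constant value by $[L]\in Q$. It depends on the valuation of $L$, but not on $\Sigma$, because $U(\Sigma)\cap U(\Sigma')=U(\Sigma\cup\Sigma')$. It has three properties.

**(V1)** If $O_L$ is the local ring of a component $C$ of some model, then $[L]=[P]$ for any $P\in Y(F)$ with smooth reduction on $C$. This was shown in the proof above.

**(V2)** If $O_L$ is centred at a $\kappa$-point $z$ of some model, then $[L]=[P]$ for some $P$ reducing to $z$. Indeed, choose nonzero generators $g_j$ of the ring of an affine neighbourhood of $z$ that vanish at $z$. Choose $c_j\in\mathfrak m$ with $g_j/c_j\in O_L$. Every point of $U(\{g_j/c_j\})$ reduces to $z$.

**(V3)** Suppose that $[P]$ is constant on $U(\Sigma)$. If $L'$ is a vertex and $\iota:L\to L'$ is a $K$-embedding with $\iota(\Sigma)\subset O_{L'}$, then $[L']=[L]$. Indeed, the corresponding map of curves sends $U(\iota\Sigma)$ into $U(\Sigma)$ and commutes with $x$.

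**Lemma 3.6.** *Any two vertices $L_1,L_2$ over the same $\gamma$ satisfy $[L_1]=[L_2]$.*

*Proof.* We construct a third vertex that can be compared with both. Keep $y=x/b$. For $j=1,2$, choose a finite set $\Sigma_j\subset O_{L_j}$ that generates $L_j$ over $K$ and such that $[P]$ is constant on $U(\Sigma_j)$.

*Step 1: an independent point of $X$.* Let $H$ be the henselization of $(K,v_\gamma)$, and let $E/H$ be given by Lemma 2.1(b). By hypothesis $X(E)\ne\emptyset$. Embed the valued fields $L_j$ in $\bar E$ over $K$, and put $E_j=EL_j$.

Since $G_E\to G_H$ is surjective, so is $G_{E_j}\to G_{HL_j}$. The field $F$ is algebraically closed in $HL_j=L_j^h$, hence also in $E_j$. Therefore $\tilde E_j/\kappa$ is regular.

The extension $E_j/E$ is unramified. So $O_{E_j}=O_E[T]/(f_j)$, where $f_j$ is monic with separable irreducible reduction.

*Step 2: a smooth model.* Choose a finitely generated extension $M/K$ inside $E$ with $X(M)\neq\emptyset$. Take it large enough to contain the coefficients of the $f_j$, and of polynomials in $O_E[T]$ representing the elements of the $\Sigma_j$. By $(\ast)$, the extensions $M/F$ and $\tilde M/\kappa$ have the same transcendence degree $r\geq1$. In particular, $M$ has value group $\Gamma$.

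Since $F$ is defectless and $\tilde M/\kappa$ is separable, the theorem of Knaf and Kuhlmann [KnK, Thm. 3.4] applies. It says that $M^h$ is a finite unramified extension of $F(t_1,\dots,t_r)^h$, for suitable $t_i\in O_M$ on which the valuation is the Gauss valuation. As $O[\mathbf t]$ is a normal domain, $O_{M^h}$ is a filtered union of étale $O[\mathbf t]$-subalgebras $B$.

Choose $B$ large enough that:

* $y\in B$ and $X(B\otimes_{O[y]}K)\ne\emptyset$;
* $B_j=B[T]/(f_j)$ is defined, is finite étale over $B$, and contains $\Sigma_j$.

After inverting an element of $B$ that is a unit in $O_{M^h}$, we may also assume that $B/\mathfrak mB$ embeds in $\tilde E$. Then $B_j/\mathfrak mB_j$ embeds in $\tilde E_j$. So the special fibres $V,V_1,V_2$ of $B,B_1,B_2$ are geometrically integral and étale over $\mathbf A^r_\kappa$. The function $\bar y$ is nonconstant on $V$.

*Step 3: cutting down to a curve.* By Bertini's irreducibility theorem [Jo, Thm. 6.3], the preimages $C,C_1,C_2$ of a general line in $\mathbf A^r_\kappa$ are geometrically integral. Moreover $\bar y$ is nonconstant on $C$, because a general line joins the images of two geometric points of $V$ at which $\bar y$ takes different values. Since $\kappa$ is infinite, there is such a line over $\kappa$. Lift it to a line $\mathbf A^1_O\subset\mathbf A^r_O$.

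Pull back $B,B_1,B_2$ to this line, and localize at the generic points of $C,C_1,C_2$. We obtain valuation rings with fraction fields $L_0,L_1',L_2'$, where each $L_j'$ is a valued extension of $L_0$. These are function fields in one variable over $F$, with residue fields regular over $\kappa$.

The residue of $y$ in $L_0$ is transcendental over $\kappa$. So $L_0$ is a finite extension of $K$ and its valuation extends $v_\gamma$. The map $B\otimes_{O[y]}K\to L_0$ gives $X(L_0)\ne\emptyset$. Hence $L_0,L_1',L_2'$ are vertices.

Finally, the maps
$$L_j=K[\Sigma_j]\subset B_j\otimes_{O[y]}K\longrightarrow L_j'$$
are $K$-embeddings that send $\Sigma_j$ into $O_{L_j'}$. By (V3), $[L_j]=[L_j']=[L_0]$ for $j=1,2$. ∎

### 3.4. From $\infty$ to $0$

Let $\bar\Gamma=\Gamma\cup\{\pm\infty\}$. We define a partial function $\varphi:\bar\Gamma\to Q$. Let $\varphi(+\infty)$ be the class of the point $0$, and let $\varphi(-\infty)$ be the class of the point $\infty$. If there is a vertex $L$ over $\gamma\in\Gamma$, put $\varphi(\gamma)=[L]$. This is well defined by Lemma 3.6.

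**Lemma 3.7.** *Let $\bar\Gamma=I\sqcup J$ with $I,J$ nonempty and $I<J$. Then $\varphi$ is defined and constant on a closed interval with one endpoint in $I$ and the other in $J$.*

*Proof.* Since $\Gamma$ is divisible, we can order $\Gamma\oplus\mathbf Z\tau$ so that $I<\tau<J$. The valuation $v_\tau$ has residue field $\kappa$. Apply Lemma 2.1(a) to the henselization of $(K,v_\tau)$, and use the hypothesis on $X$. We get a finite extension $L/K$ with $X(L)\neq\emptyset$, and a valuation $w$ on $L$ extending $v_\tau$ with residue field $\kappa$.

Then $L=F(Y)$ for an $X$-curve $Y$. Take a model for which $S$ contains the zeros and poles of $x$. The centre $z$ of $w$ is a $\kappa$-point.

If $z$ is a node, it is split. Indeed, Lemma 3.3 over $\bar F$ gives $x=cu^s\varepsilon$, and $s\ne0$ because $w(x)\notin\Gamma$. So $x$ has different valuations $v(c)$ and $v(c)+s\lambda$ along the two branches, and these cannot be Galois conjugate.

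In both the smooth and the nodal case we may therefore write $x=cu^s\varepsilon$ over $F$, with $s\neq0$. Put
$$\gamma_0=v(c),\qquad \gamma_1=v(c)+s\lambda\in\bar\Gamma .$$
Since $0<w(u)<\lambda$, the element $\tau$ lies strictly between $\gamma_0$ and $\gamma_1$. So one of them is in $I$ and the other is in $J$.

There are $F$-points reducing to $z$. By Lemma 3.4, these points and the $F$-points with smooth reduction on a component through $z$ all have the same class $\theta\in Q$. We show that $\varphi=\theta$ on the closed interval between $\gamma_0$ and $\gamma_1$.

*The endpoint $\gamma_0$.* On the component of the $u$-branch, the reduction of $x/c$ has order $s\ne0$ at $z$, so it is nonconstant. This component is geometrically integral, so it defines a vertex over $\gamma_0$. Its class is $\theta$ by (V1).

*The endpoint $\gamma_1$.* In the nodal case, apply the same argument to the other branch. In the smooth case, $z$ is the reduction of a rational point of $S$ at which $x$ has order $s$. This point maps to $0$ if $\gamma_1=+\infty$, and to $\infty$ if $\gamma_1=-\infty$. So $\varphi(\gamma_1)=\theta$.

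*Interior points.* Write $\gamma=v(c)+s\,v(b)$ with $b\in F$ and $0<v(b)<\lambda$. Give $F(t)$ the Gauss valuation. The substitution $u\mapsto bt$ defines a point of $Y$ over $F(t)^h$. At this point $x/(cb^s)$ has residue in $\kappa^\times\bar t^{\,s}$, which is transcendental over $\kappa$.

This point therefore gives an embedding $L\subset F(t)^h$. The induced valuation on $L$ extends $v_\gamma$, has residue field inside $\kappa(\bar t)$, and is centred at $z$. It defines a vertex over $\gamma$, whose class is $\theta$ by (V2). ∎

*Proof of Proposition 3.1.* Let $I$ be the set of $\gamma\in\bar\Gamma$ such that $\varphi$ is defined and constant on $[-\infty,\gamma]$. It is a nonempty initial segment. If its complement $J$ were nonempty, Lemma 3.7 would show that some element of $J$ lies in $I$. Hence $I=\bar\Gamma$, and $\varphi(-\infty)=\varphi(+\infty)$. So $0$ and $\infty$ have the same class in $Q$. ∎

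## 4. A transfer theorem

A *Tsen field* is a field of transcendence degree at most one over an algebraically closed subfield. Call a $k$-scheme *soluble* if it is locally of finite type and has a point in every test field and every Tsen field containing $k$. Solubility is preserved by extension of $k$.

Say that a property of field extensions $E/k$ is *representable* if there is a $k$-scheme $W$, locally of finite type, such that the property holds exactly when $W(E)\ne\emptyset$.

**Lemma 4.1.** *The following properties of $E/k$ are representable. All schemes are assumed locally of finite type.*

1. *For a given $k$-scheme $Z$: the scheme $Z_E$ has a zero-cycle of degree one.*
2. *For a given $k(x)$-scheme $X$: we have $x\in N_1(X/E(x))$.*
3. *For a given finite extension $K$ of $k(\mathbf t)=k(t_1,\dots,t_j)$ and a given $K$-scheme $Z$: the scheme $Z$ has a zero-cycle of degree one over every residue field of $K\otimes_{k(\mathbf t)}E(\mathbf t)$.*

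*Proof.* Suppose that $E$ has the property. It suffices to find a finitely generated $k$-subalgebra $R\subset E$ such that every field receiving a $k$-homomorphism from $R$ has the property. We then take for $W$ the disjoint union of these schemes $\operatorname{Spec}R$, one for each isomorphism class.

Let $R(\mathbf t)$ be the localization of $R[\mathbf t]$ at the polynomials whose coefficients generate the unit ideal. This $k(\mathbf t)$-algebra is functorial in $R$, and $E(\mathbf t)=\bigcup_R R(\mathbf t)$.

Property 1 says that there are two finite $E$-schemes mapping to $Z$ whose degrees differ by one. They descend to finite free schemes over some $R$.

Property 2 says that there are a finite $E(x)$-algebra $B$, a point of $X(B)$, and a unit of $B$ of norm $x$. Nonreduced algebras may be allowed, since the norm from $B$ is a product of powers of norms from its residue fields. These data descend to a finite free algebra over some $R(x)$.

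For property 3, let the $K$-scheme $Z'$ represent property 1 for $Z$. The property says that $Z'$ has a point over the quotient of $K\otimes_{k(\mathbf t)}E(\mathbf t)$ by an ideal generated by finitely many nilpotent elements. These data descend to some $R(\mathbf t)$.

In each case the descended data persist under any homomorphism from $R$ to a field. ∎

Call $\alpha\in \mathrm K_r(k)$ *good* if $\alpha\in N_r(W/k)$ for every soluble $k$-scheme $W$.

**Theorem 4.2.** *Let $k$ be any field and let $\alpha\in \mathrm K_r(k)$ be good.*

(a) *The class $\{\alpha,x\}\in \mathrm K_{r+1}(k(x))$ is good.*

(b) *Let $K/k$ be finitely generated of transcendence degree $n$, let $0\le q\le n$, and let $Z\subset\mathbf P^m_K$ be a hypersurface of degree $d$ with $d^{\,n+1-q}\le m$. Then $\{\alpha,\beta\}\in N_{r+q}(Z/K)$ for every $\beta\in \mathrm K_q(K)$.*

*Proof.* (a) Let $X$ be a soluble $k(x)$-scheme. Let $W$ represent the property $x\in N_1(X/E(x))$. We show that $W$ is soluble.

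By Proposition 3.1, $W$ has a point in every test field containing $k$.

Let $E\supset k$ have transcendence degree at most one over an algebraically closed subfield $\Omega$. The compositum $E\cdot\overline{\Omega(x)}$ is a Tsen field containing $k(x)$. So $X$ has a point over $EM$ for some finite extension $M/\Omega(x)$. By Tsen's theorem, $x$ is a norm from $M$. Since $E/\Omega$ is regular, $EM=E(x)\otimes_{\Omega(x)}M$. Hence $x\in N_1(X/E(x))$, and $W(E)\ne\emptyset$.

Since $\alpha$ is good, we can write $\alpha=\sum_j N_{k_j/k}(\alpha_j)$ with $k_j/k$ finite and $x\in N_1(X/k_j(x))$. The projection formula gives $\{\alpha_j,x\}\in N_{r+1}(X/k_j(x))$. Therefore
$$\{\alpha,x\}=\sum_jN_{k_j(x)/k(x)}\{\alpha_j,x\}\in N_{r+1}(X/k(x)).$$

(b) Since $q\le n$, the group $\mathrm K_q(K)$ is generated by symbols whose entries are algebraically independent over $k$. To see this, treat the entries in order. If an entry $f$ is algebraic over the field generated by $k$ and the preceding entries, write $f=(fg)/g$ with $g\in K$ transcendental over that field.

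So assume that $\beta=\{x_1,\dots,x_q\}$ has algebraically independent entries. Put $K_0=k(x_1,\dots,x_q)$, and choose a transcendence basis $\mathbf t$ of $K/K_0$. Let the $K_0$-scheme $X$ represent property 3 of Lemma 4.1 for $Z$ and $K/K_0(\mathbf t)$.

For any extension $E/K_0$, the residue fields of $K\otimes_{K_0(\mathbf t)}E(\mathbf t)$ are finitely generated of transcendence degree $n-q$ over $E$. If $E$ is a test field, Lemma 2.2 applies to them. If $E$ is a Tsen field, they are $C_{n+1-q}$ by the Tsen–Lang theorem. Hence $X$ is soluble.

Applying (a) $q$ times gives
$$\{\alpha,x_1,\dots,x_q\}=\sum_jN_{E_j/K_0}(\beta_j)\quad\text{in }\mathrm K_{r+q}(K_0),$$
with $E_j/K_0$ finite and $X(E_j)\ne\emptyset$.

Restrict this identity to $K$. By the base change formula for norms [GSz, §7.3], $\{\alpha,\beta\}$ is a sum of multiples of norms from the residue fields $M$ of the algebras
$$K\otimes_{K_0}E_j=K\otimes_{K_0(\mathbf t)}E_j(\mathbf t).$$
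Over each such $M$, the hypersurface $Z$ has a zero-cycle of degree one, so $N_{r+q}(Z/M)=\mathrm K_{r+q}(M)$. Transitivity of norms finishes the proof. ∎

## 5. Proofs of the main theorems

### Proof of Theorem A

Let $k$ be $\mathbf F_p$ or a perfect PAC field. The class $1\in \mathrm K_0(k)$ is good. If $k$ is perfect PAC, this holds because $k$ is a test field. If $k=\mathbf F_p$, its $\mathbf Z_2$-extension and its $\mathbf Z_3$-extension are test fields. So every soluble scheme has closed points of degrees $2^a$ and $3^b$ for some $a,b$.

Suppose that $i+q\ge n+1$. If $q\le n$, apply Theorem 4.2(b) with $\alpha=1$ to every finite extension of $K$. This shows that $K$ is $C_i^q$.

If $q\ge n+1$, we recall the known argument. For a prime $\ell$ different from the characteristic, $\operatorname{cd}_\ell K\le n+1$. By the norm residue theorem, norms between finite extensions of $K$ are then surjective on $\mathrm K_q/\ell$. In characteristic $p$, the Bloch–Kato–Gabber theorem embeds $\mathrm K_q/p$ in $\Omega^q=0$. The cokernel of a norm map has finite exponent, so it vanishes. Thus $K$ is $C_0^q$, and hence $C_i^q$.

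Conversely, let $k=\mathbf F_p$ and $i+q\le n$. Put $j=n-q\geq i$. A system of parameters at a smooth closed point of a model of $K$ gives fields $K=k_n,k_{n-1},\dots,k_0$. Each $k_{s-1}$ is the residue field of a divisorial valuation of $k_s$, and $k_0$ is finite.

Start with the norm form of the quadratic extension of $k_0$. Repeatedly lift the current form $\psi$ to the next field and replace it by $\psi\perp t\psi$, where $t$ is a uniformizer. This gives an anisotropic quadratic form in $2^{j+1}$ variables over $k_j$. By Springer's theorem, all closed points of its quadric $Z_j$ have even degree.

Lift the coefficients successively to obtain a quadric $Z\subset\mathbf P^m_K$, with $m=2^{j+1}-1\ge2^i$. The composite of $q$ residue maps $\mathrm K_q(K)\to \mathrm K_0(k_j)=\mathbf Z$ is surjective. By properness and the compatibility of residues with norms [GSz, Cor. 7.4.3], it sends $N_q(Z/K)$ into $N_0(Z_j/k_j)\subset2\mathbf Z$. So $K$ is not $C_i^q$. ∎

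### Proof of Theorem B

By Theorem 4.2(b), the first assertion follows once every $a\in k^\times$ is good. Let $W$ be a soluble $k$-scheme.

*Local fields.* We adapt the argument of [GSh, Appendix A.1]. Uniformizers generate $k^\times$, so let $a$ be a uniformizer. Lift its Artin symbol to $\sigma\in\operatorname{Aut}(\bar k/k)$, and let $E$ be the fixed field of $\sigma$.

Since $\sigma$ lifts Frobenius, all finite extensions of $E$ are unramified. The $\mathbf Z_2$-extension and the $\mathbf Z_3$-extension of $E$ are therefore test fields. So $W$ has a zero-cycle of degree one over $E$, hence over a finite extension $k'\subset E$ of $k$. By local class field theory $a$ is a norm from $k'$; here purely inseparable extensions of local fields have surjective norm. Thus $a\in N_1(W/k)$.

*Totally imaginary number fields.* We follow the argument of [Iz, §1]. Choose a finite extension $L_1/k$ with $W(L_1)\ne\emptyset$. Then $a$ is a local norm from $L_1$ outside a finite set of places, all non-archimedean.

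At each of these places $v$, the local case shows that $a$ is a product of norms from finite extensions $M/k_v$ with $W(M)\ne\emptyset$. By Greenberg's approximation theorem, each such $M$ contains a finite extension of $k$ over which $W$ has a point. We thus get finite extensions $L_1,\dots,L_r$ of $k$, with $W(L_j)\neq\emptyset$, such that $a$ is everywhere locally a norm from $\prod_j L_j$.

Lemma 2.1(b), for the trivial valuation, shows that $W$ has a point over a regular extension of $k$. So $W$ contains a geometrically integral subvariety. By Hilbert's irreducibility theorem, $W$ has a point over a finite extension $L_0/k$ that is linearly disjoint from the Galois closure of $L_1\cdots L_r$. Under this disjointness condition, norms from $L_0\times\dots\times L_r$ satisfy the Hasse principle [DW, Thm. 1]. Hence $a\in N_1(W/k)$.

*The field $k(x)$.* By Milnor's exact sequence, $\mathrm K_2(k(x))$ is generated by $\mathrm K_2(k)$ and the elements $N_{k'(x)/k(x)}\{a,x-\xi\}$, where $k'=k(\xi)$ is finite over $k$ and $a\in k'^\times$. The last assertion therefore follows from the first, applied with $n=q=1$ over $k$ and over each $k'$. ∎
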